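# Monotone Variational Inequalities with Limited Memory: Quasi-Polynomial Method and Matching Lower Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the oracle complexity of monotone variational inequalities in dimension $d$ for methods that cannot store a $d\times d$ matrix. Write the accuracy as $\varepsilon=d^{-K}$, so that Mirror Prox makes $d^{O(K)}$ queries. For every fixed $\gamma>0$ we give a method with $d^{1+\gamma}\,\mathrm{polylog}(1/\varepsilon)$ bits of memory that makes only $d^{O(\log K)}$ queries. It applies to every bounded monotone operator, needs no smoothness, and tolerates an inexact oracle. We also prove that a method with $d^{2-\gamma}$ bits needs $d^{\Omega(\log K)}$ queries, even if the operator is Lipschitz and strongly monotone and the oracle error is $2^{-d}$. Thus, for $K=d^{o(1)}$, the complexity is $d^{\Theta(\log K)}$ for every memory exponent strictly between one and two.

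## 1 Introduction

Two families of methods solve monotone variational inequalities (VIs). The extragradient method [1], Mirror Prox [2] and the universal Mirror Prox of Stonyakin, Gasnikov, Dvurechensky, Titov and Alkousa [3] keep a few vectors. They make $O(\varepsilon^{-2/(1+\nu)})$ queries for an operator with Hölder exponent $\nu$. Cutting-plane methods [4] make $\mathrm{poly}(d,\log(1/\varepsilon))$ queries, but store $d^2$ numbers. The usual optimality statements for Mirror Prox require the dimension to be polynomially large in $1/\varepsilon$. They do not tell us whether a power of $1/\varepsilon$ is the price of small memory.

Woodworth and Srebro [5] posed this question for convex minimization. The lower bounds known there [6–9] are polynomial in $d$. Recursive cutting planes [10] with $d^{2-\gamma}$ bits improve on gradient methods only when $\log(1/\varepsilon)$ is at least a power of $d$. For feasibility problems with a separation oracle, Blanchard [11] proved that deterministic methods with $d^{2-\gamma}$ bits do need a power of $1/\varepsilon$ when $\log(1/\varepsilon)=d^{o(1)}$. He proved the same for randomized methods with $d^{5/4-\gamma}$ bits; see also [12]. Linear systems, in contrast, can be solved in nearly linear space and polynomial time [13].

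We show that monotone VIs lie strictly between these two cases, and we find their complexity up to a constant factor in the exponent. The main result is the method (Theorem 1). It uses the oracle as its memory: a preconditioner is recomputed from values of the operator near a small number of stored points. Two difficulties arise. A monotone operator has no potential, and its skew part may be huge. Also, the informative values may occur only on sets of tiny measure. We treat the first difficulty by a path-following scheme and the second by a volume argument. Theorem 2 shows that the resulting bound is tight.

Several ingredients have classical sources. Lemma 3 is a discrete Korn inequality. Lemma 4 is related to the homogeneous model of [14]. The volume argument is in the spirit of the Alexandrov–Bakelman–Pucci estimate. The lower bound uses a union bound over memory states [15] and layers of random subspaces [6, 11].

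## 2 Preliminaries

Let $|\cdot|$ be the Euclidean norm, $\mathbb B$ its unit ball, and $|u|_P^2=\langle Pu,u\rangle$. Let $Q\subset\mathbb R^d$ be a known convex compact set with $\mathbb B\subseteq Q\subseteq d\,\mathbb B$. By John's theorem, every convex body can be put in this position. Let $g:Q\to\mathbb R^d$ be monotone, with $|g|\le1$. The goal is to find $\hat x\in Q$ with
$$\mathrm{Gap}(\hat x)=\sup_{u\in Q}\langle g(u),\hat x-u\rangle\le\varepsilon .$$
Throughout, $\varepsilon=d^{-K}$ with $K\ge2$, $L=\log_2(1/\varepsilon)\le d$, and $d$ is sufficiently large.

An *oracle with error $\delta$* is a fixed map $\tilde g$ with $|\tilde g-g|\le\delta$. We use the memory model of [5]. The query, the next memory state and the output are arbitrary functions of the time, the current state and, for the update, the answer. Only the state is limited in size. A randomized method is a distribution over deterministic ones, so it may reread its random numbers.

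We write $a\lesssim b$ if $a\le d^{C}b$ for an absolute constant $C$, and likewise in the semidefinite order. "With high probability" (w.h.p.) means with failure probability at most $\exp(-\log^3d)$. We identify operators with their graphs and use standard facts on maximal monotone operators [16].

Call a matrix $Y$ *firm* if $|Yu|^2\le\langle Yu,u\rangle$ for all $u$. This means $\|2Y-I\|\le1$, so it is preserved by transposition and averaging. The Jacobian of a resolvent $X$ is firm almost everywhere. If $W$ is uniform in $\mathbb B$, integration by parts shows that
$$(d+2)\,\mathbb E[X(W)W^T]=\tfrac{d+2}{2}\,\mathbb E[(1-|W|^2)DX(W)]\quad\text{is firm.}\tag{1}$$

A matrix is *implicit* if its entries are recomputed on request. The next lemma is standard; compare [13].

**Lemma 1.** *Let an implicit $d\times d$ matrix have $b$-digit entries, $b\ge\log d$. Any entry of its inverse, or of its Cholesky factor if it is positive definite, can be computed to $b$ digits with $\mathrm{poly}(d,b)$ requests and $O(db)$ bits.*

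*Proof.* These entries are expressed through minors. Scale a submatrix $A$ to be integral. For a prime $p>d$, compute the traces of $A,\dots,A^d$ modulo $p$ by applying $A$ repeatedly to basis vectors. Newton's identities give $\det A$ modulo $p$. The determinant has $O(db)$ bits and is recovered by Chinese remaindering. ∎

**Lemma 2.** *Let $F$ be $\mu$-strongly monotone, $\mu\le1/2$, with a zero $X$ such that $|X|\le1/\mu$. Suppose $\mu|v|\le\langle v,z\rangle+(1+|z|^2)/\mu$ for all $(z,v)\in F$. Then $X$ can be found within distance $\mu$ using $\mu^{-O(1)}$ evaluations and $O(1)$ vectors.*

*Proof.* Put $s=\mu^6/100$, $\alpha=s\mu$ and $X'=(1-s)X$. If $|z-X|\ge\mu/2$ and $|z|\le3/\mu$, then
$$\langle v,z-X'\rangle=(1-s)\langle v,z-X\rangle+s\langle v,z\rangle\ge\alpha|v|+\mu^3/10 .$$
So the step $z\leftarrow z-\alpha v/|v|$ decreases $|z-X'|^2$ by at least $\alpha^2$. Starting from $0$, the iterates come within $\mu/2$ of $X$ in $(\alpha\mu)^{-2}$ steps, and afterwards stay within $\mu$. ∎

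## 3 Inexact Oracle and Local Norm

In Sections 3–5, operators are maximal monotone, are defined on all of $\mathbb R^d$, and grow at most linearly.

**Definition 1.** An *$\eta$-oracle* for $F$ is a deterministic procedure that maps $z$ to a vector $v$ with $\langle v-v',z-z'\rangle\ge-\eta(1+|z|+|z'|)^2$ for all $(z',v')\in F$.

Choosing $(z',v')\in F$ with $z'+v'=z+v$ shows that $(z,v)$ lies within $\sqrt{2\eta}\,(1+|z|+|z'|)$ of the graph.

**Remark 1 (precision).** Our operators arise from $g$ by $O_\gamma(\log K)$ nested operations: affine changes of variables, sums, additions of affine monotone maps, and the operation of Lemma 4. Each preserves Definition 1 and multiplies magnitudes and errors by $2^{O(L)}$. We keep $L^3$ digits and assume $\delta\le2^{-L^3}$. Every computed pair then lies within $2^{-L^2}$ of the relevant graph, whereas all tolerances below are $2^{-O(L)}$. We therefore omit these errors from the formulas.

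**Lemma 3.** *Let $b\in F(0)$ and $f_i^\pm\in F(\pm e_i)$, with $\langle f_i^+-f_i^-,e_i\rangle\le2$. Let $S$ be the skew part of the matrix $J$ with columns $(f_i^+-f_i^-)/2$. Then, for $(p,f)\in F$,*
$$|f-b-Sp|_\infty\le\langle f-b,p\rangle+18(1+|p|_1).$$
*In particular, the left side is at most $54$ when $|p|_1\le1/2$.*

*Proof.* Put $g_i^\sigma=f_i^\sigma-b$. Monotonicity gives $0\le\sigma\langle g_i^\sigma,e_i\rangle\le2$ and, for $i\ne j$,
$$\sigma'\langle g_i^\sigma,e_j\rangle+\sigma\langle g_j^{\sigma'},e_i\rangle\le4 .$$
The four left sides sum to zero, so each has absolute value at most $12$. Multiply by $\sigma\sigma'$ and average, first over $\sigma'$ and then over $\sigma$. This gives $|\sigma\langle g_i^\sigma,e_j\rangle+J_{ij}|\le12$ and $|J_{ji}+J_{ij}|\le12$. Hence $|g_i^\sigma-\sigma Se_i|_\infty\le18$. Now apply the monotonicity of $F-b-S$ to the points $p$ and $\sigma e_i$. ∎

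**Definition 2.** Let $P\succ0$ and $\kappa=108d^2$. An operator $H$ is *$P$-regular* if there is a skew matrix $S$ such that
$$\langle v,z\rangle\ge|z|_P^2,\qquad|v-Sz|_{P^{-1}}\le\kappa|z|_P\qquad\text{for all }(z,v)\in H .$$

Regularity is preserved by linear changes of variables and by adding a skew matrix. Also, $H+\lambda I$ is $(P+\lambda I)$-regular.

**Lemma 4.** *Let $G$ be strongly monotone, $c\in\mathbb R^d$ and $e>0$. Put $O(x)=(G(c+x)-G(c-x))/e$ and*
$$H_{c,e}=\{(tx,tv):\ t\ge0,\ v\in O(x),\ \langle v,x\rangle=1\}.$$
*Then $H_{c,e}$ is maximal monotone and $P$-regular for some $P$. It can be evaluated by bisection.*

*Proof.* Monotonicity follows from the identity
$$\langle tv-t'v',tx-t'x'\rangle=tt'\langle v-v',x-x'\rangle+(t-t')^2 .$$
Since $O$ is odd and strongly monotone, each ray contains exactly one admissible $x$. So $H_{c,e}$ is closed and locally bounded, with nonempty convex values, and hence is maximal.

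To evaluate it, bisect along the ray. Then take the convex combination of the last two values for which $\langle v,x\rangle=1$. The same identity shows that this satisfies Definition 1.

The function $q(z)=\langle H_{c,e}(z),z\rangle$ is single-valued, even and homogeneous of degree two. Choose a basis of maximal determinant in $\{q\le1\}$. In this basis $q(e_i)=1$ and $q(z)\ge|z|_\infty^2$. Lemma 3 and homogeneity give $|v-Sz|_\infty\le108|z|_1$. Take $P=I/d$ in this basis. ∎

## 4 Path-Following Method

We construct two mutually recursive procedures, for $\log_2d\le\ell=O(L)$.

- **Solve$(\ell)$** receives a $2^{-\ell}$-strongly monotone $G$ with $|G(x)|\le2^\ell(1+|x|)$. It finds the zero $x_*$ within distance $2^{-\ell}$.
- **Norm$(\ell)$** receives a $P$-regular $H$, where $P$ is unknown and $2^{-\ell}I\preceq P\preceq I$. It returns an implicit $M$ with $P\preceq M\preceq\chi P$. The number $\chi\lesssim1$ is fixed in Section 5.

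This section reduces Solve to Norm.

**Definition 3.** For $r\le1$, a triple $(c,e,A)$ is an *$r$-frame* if the operator $F(p)=A^TG(c+Ap)/e$ has its zero $p_*$ in $\mathbb B$ and
$$r|f|\le\langle f,p\rangle+1+|p|\qquad\text{for all }(p,f)\in F.\tag{2}$$

**Lemma 5.** *There is $\chi_1\lesssim1$ with the following property. Given an $r$-frame $(c,e,A)$ and $s\in(0,1]$, one obtains w.h.p. an $r'$-frame $(c',\chi_1se,AB')$ with $r'=(sr)^{2/3}/\chi_1$. Computing $c'$, or an entry of $B'$, takes $(d/sr)^{O(1)}$ evaluations of $F$.*

*Proof.* Put $\rho=(sr)^{1/3}$ and $\lambda=s/\rho^2$. Let $X(a)$ be the zero of $F(x)+sx+\lambda(x-a)$. This resolvent is a contraction with factor $1/(1+\rho^2)$. Hence there is $a$ with $a=\mathbb EX(a+\rho W)$, where $W$ is uniform in $\mathbb B$. Write
$$X=X(a+\rho W),\qquad v=\lambda(a+\rho W-X)-sX\in F(X).$$
Then $|X-a|\le2\rho$ and $\mathbb Ev=-sa$. Moreover,
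$$0\le\mathbb E\langle v,X-p_*\rangle\le s/4-s(|a|^2-|a|).$$
So $|a|\le2$, $|X|\le4$ and $|\langle v,X-a\rangle|\le14s$. By (2), $\langle v,a\rangle\ge-19$. Its mean is nonpositive, so $\mathbb E|\langle v,a\rangle|\le38$.

Put $V=\mathbb E[XW^T]$ and $U=\mathbb E[vW^T]$, so that $|U^Ta|\le38$. For $(p,f)\in F$ and $|w|\le1$ we have $\mathbb E[(1+\langle w,W\rangle)\langle v-f,X-p\rangle]\ge0$. Optimizing over $w$ gives
$$|V^Tf+U^T(p-a)|\le\langle f,p-a\rangle+28s+2s|p-a| .$$
Add $s$ times (2), and put $\xi=p-a/(1+s)$:
$$|V^Tf+U^T\xi|+\rho^3|f|\le(1+s)\langle f,\xi\rangle+Cs(1+|\xi|).\tag{3}$$

By (1), $Y=(d+2)V/\rho$ is firm. Define $B^{-1}=I+(I-Y)^T/\rho$. Then $\|B\|\le1$ and
$$(d+2)U^T=s(B^{-1}-I-\rho Y^T).$$
Thus $\|U^TB\|\le3s$. Applying (3) at $(p_*,0)$ gives $|B^{-1}\xi_*|\lesssim1$.

Next, $(1+\rho)B^Tf=\rho f+B^TYf$ and $|Yf|^2\le|Y^Tf|\,|f|$. Therefore
$$|B^Tf|\le2\rho|f|+|Y^Tf|/\rho\lesssim\rho^{-2}\bigl(\rho^3|f|+|V^Tf|\bigr).$$
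With $\xi=B\zeta$, inequality (3) now yields
$$\rho^2|B^Tf|\lesssim\langle B^Tf,\zeta\rangle+C's(1+|\zeta|).$$
Rescaling $\zeta$ so that the zero lies in $\mathbb B$ gives the new frame.

It suffices to know $a$ and $Y$ within $(sr/d)^{O(1)}$, because the term $\rho^3|f|$ in (3) absorbs the error in the center. They are computed by Lemma 2, sample means and the contraction iteration. Entries of $Y$ are recomputed from the same samples, and Lemma 1 gives $B$. ∎

Each use of Lemma 5 multiplies the cost of an evaluation by $d^{O(1)}$. We therefore discard the matrix after a bounded number of uses and rebuild it by Norm. Put $r_0=\chi_1^{-6}$.

**Algorithm 1 (Solve).** Start with $c=0$ and $e=2^{C\ell}$. Repeat the following until $e\le2^{-C\ell}$, then return $c$.

1. Apply Norm to $H_{c,e}$, after rescaling.
2. Build from the result a frame centered at $c$.
3. Apply Lemma 5 a bounded number of times to get an $r_0$-frame $(c',e/2,A')$.
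4. Replace $(c,e)$ by $(c',e/2)$ and erase everything else.

**Lemma 6.** *Algorithm 1 is correct. It makes $O(\ell)$ calls to Norm$(O(\ell))$, and $d^{O(1)}$ evaluations of $G$ and of entries of the returned matrices.*

*Proof.* The invariant is that $(c,e)$ belongs to some $r_0$-frame. Initially $A=2^{2\ell}I$ works. In such a frame, (2) gives $|f|\le4/r_0$ for $|p|\le r_0/2$. With $q$ as in Lemma 4, it follows that
$$q(x_*-c)\lesssim1,\qquad|\langle G(c),x_*-c\rangle|\lesssim e.\tag{4}$$
Strong monotonicity gives $q(x)\ge2^{-\ell}|x|^2/e$, which proves the accuracy of the output. The set $\{q\le1\}$ lies between balls of radii $2^{\pm O(\ell)}$, so Step 1 is a call to Norm$(O(\ell))$.

For Step 2, choose $A$ with $A^TMA=I/(4\kappa)$, and let $F(p)=A^TG(c+Ap)/e$. Since $q(2Ae_i)\le1$, Lemma 3 applies to $F$ and gives $b$ and $S$. By (4) and Lemma 3 at $(p_*,0)$, we have $|p_*|\lesssim1$ and $|b+Sp_*|\lesssim1$.

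Put $p_1=-(S+I)^{-1}b$. Then $|(S+I)(p_*-p_1)|\lesssim1$, and so $|p_1|\lesssim1$. Choose $B$ with
$$BB^T=(S+I)^{-1}(S+I)^{-T}+p_1p_1^T .$$
The set $B\,\mathbb B$ consists of the points $(S+I)^{-1}w+tp_1$ with $|w|^2+t^2\le1$. Since $\|S(S+I)^{-1}\|\le1$ and $\langle Sp_1,p_1\rangle=0$, we get
$$\|B\|,\quad|B^{-1}p_*|,\quad\|B^TSB\|,\quad|B^Tb|\ \lesssim\ 1 .$$
By Lemma 3, the operator $B^TF(B\,\cdot)$ is bounded by some $\Gamma\lesssim1$ on a ball of radius $r_1\gtrsim1$. Monotonicity against the points of this ball gives $r_1|f|\le\langle f,p\rangle+\Gamma(r_1+|p|)$ on its graph. After rescaling we have an $r$-frame with $r\gtrsim1$, at a level $e'\lesssim e$.

In Step 3, one use of Lemma 5 with a suitable $s\gtrsim1$ lowers the level to $e/2$. Further uses with $s=1/\chi_1$ keep the level and replace $r$ by $r^{2/3}\chi_1^{-5/3}$. A bounded number of them gives $r\ge r_0$. ∎

## 5 Storing a Norm in the Oracle

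Let $H$ be an input of Norm$(\ell)$. We first remove its skew part in the directions where $P$ is small.

**Lemma 7.** *For $\vartheta\in(0,1)$, one obtains w.h.p. an implicit skew matrix $T$, at $d^{O(1)}$ evaluations per entry, such that $F=H-T$ satisfies*
$$|f|\lesssim|z|,\qquad|\langle f,u\rangle|\lesssim|z|\bigl(\vartheta^{-3}|u|_P+\vartheta|u|\bigr)\qquad\text{for all }(z,f)\in F,\ u\in\mathbb R^d .$$

*Proof.* Let $J$ have columns $H(e_i)$, and let $A$ be its symmetric part. Regularity gives
$$|\langle H(z)-Jz,u\rangle|\lesssim|z|\,|u|_P,\qquad\|A\|\lesssim1,\qquad\langle Au,u\rangle\lesssim|u|_P|u| .$$
Take $d^2$ standard Gaussian vectors $Z_i$. Put $r_i=H(Z_i)-JZ_i$ and $N=\sum r_ir_i^T$, so that $N\lesssim P$.

Suppose $|u|=1$ and $\langle Au,u\rangle=-a<0$. Then $\langle H(z)-Jz,u\rangle$ increases along $u$ with slope at least $a$. So the slab $|\langle r,u\rangle|\le a/2$ has probability less than $1/2$. Slabs have VC dimension $O(d)$, so w.h.p. every such slab misses some $r_i$. Hence $\langle Au,u\rangle\ge-2|u|_N|u|$ for all $u$.

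Put $\Pi=\vartheta^4(N+\vartheta^4I)^{-1}$. Then $|\Pi u|_N\le\vartheta^2|u|/2$ and $|(I-\Pi)u|\lesssim\vartheta^{-2}|u|_P$. The matrix $\Pi A\Pi+\vartheta^2I$ is therefore positive semidefinite, and its quadratic form is $\lesssim\vartheta^{-2}|u|_P|u|+\vartheta^2|u|^2$. Its norm is $\lesssim1$, so
$$|\Pi A\Pi u|\lesssim\vartheta^{-3}|u|_P+\vartheta|u| .$$
Let $E=A+A\Pi-\Pi A$. Since $E^T=(A+\Pi A)(I-\Pi)+\Pi A\Pi$, the same bound holds for $|E^Tu|$. The matrix $T=J-E$ is skew, and $F(z)=H(z)-Jz+Ez$. ∎

Fix $\theta\ge2^{-\ell/23}$, and let $F$ be given by Lemma 7 with $\vartheta=\theta^3$. Consider at most $1/\theta$ vectors $a$, each within $\theta^2$ of a value of $F$ at a point of norm at most $1/\theta$. Put $N=\sum aa^T$. For $\sigma\ge\theta$, call the family *$\sigma$-spanning* if $P\preceq M':=N/\theta+\sigma I$. Lemma 7 then gives
$$P\preceq M'\lesssim\theta^{-22}P+\sigma I\lesssim\sigma2^\ell P.\tag{5}$$
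In coordinates where $M'=I$, the parameter of Norm drops to $\ell-\log_2(1/\sigma)+O(\log d)$.

**Lemma 8.** *For some $\chi\lesssim1$, Norm$(\ell)$ can be implemented with $2^{O(\ell)}$ evaluations per entry.*

*Proof.* Take $\theta=2^{-\ell/23}$ and $\lambda=\theta^{1/10}$. Let $X(W)$ be the zero of $F(x)+\lambda(x-W)$, and put $a=\lambda(W-X)\in F(X)$. Then $|X|_P^2\le\langle a,X\rangle\le\lambda$. The firm matrix $Y$ of (1) satisfies
$$\|YP^{1/2}\|^2\le\mathrm{tr}(PY)\lesssim\sqrt\lambda,\qquad(I-Y)^Tu=(d+2)\lambda^{-1}\mathbb E[W\langle a,u\rangle].$$
Take $\lfloor1/\theta\rfloor$ samples of $a$, computed by Lemma 2. Writing $u=Y^Tu+(I-Y)^Tu$, we get w.h.p.
$$|u|_P\lesssim\lambda^{1/4}|u|+|u|_N/\lambda .$$
Thus, if $\ell\ge C_0\log_2d$, the family is $\lambda^{1/3}$-spanning, and (5) decreases $\ell$ by a constant factor. Repeat until $\ell<C_0\log_2d$, and set $\chi=d^{C_0}$. The costs of the levels multiply to $2^{O(\ell)}$. ∎

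For large $\ell$ we need spanning vectors that are cheap to recompute. Let $n=d^{C_1}$ with $C_1$ a large constant, and let $\lambda\le n^{-10}$. A recursive call to Norm gives $M$ with
$$P+\lambda I\preceq M\preceq\chi(P+\lambda I).$$
Evaluate $F$ on an $M$-orthonormal basis and take the skew part. This gives a skew $S$ with $|f-Sz|_{M^{-1}}\lesssim|z|_M$ for $(z,f)\in F$.

Draw $y$ uniformly from $\mathcal Y=(S+M)\{w:|w|_M\le1\}$, and draw independent standard Gaussian vectors $Z_1,\dots,Z_n$. Define $X$ by
$$\lambda X+\frac1n\sum_{i=1}^nf_i=y,\qquad f_i\in F(X+Z_i).\tag{6}$$
A *$\lambda$-key* is a stored point $\hat X$ within $\lambda^{120}$ of $X$, found by Solve. Its *vectors* are the oracle values of $F$ at the $2nd$ points $\hat X+Z_i\pm\lambda^{100}e_l$. Each of them costs one evaluation. Let $N_{\rm key}$ be the sum of their outer products.

**Lemma 9.** *W.h.p. $|X|_M\lesssim1$. Let $E$ be a fixed subspace on which $n^6\lambda|u|^2\le|u|_M^2$. With probability at least $0.9$, there is a subspace of $E$ of dimension at least $\frac18\dim E$ on which $|u|_{N_{\rm key}}\ge\lambda^{10}|u|/10$.*

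The proof is in Appendix A.

**Lemma 10.** *Let $h\ge1$, $\lambda_1\le n^{-10}$, $\lambda_{j+1}=\lambda_j^{30}$ and $\theta=\lambda_{h+1}^2$. Take the vectors $F(e_l)$ and, for each $j\le h$, the vectors of $k=\lceil64\ell^4d^{1/h}\rceil$ independent $\lambda_j$-keys. W.h.p. this family is $\lambda_1^{1/5}$-spanning.*

*Proof.* Start with the vectors $F(e_l)$ and add the keys in the order $j=h,\dots,1$. Let $N$ be the current sum of outer products. Put $\theta_{h+1}=1$, $\theta_j=\theta_{j+1}\lambda_{j+1}$, and
$$Q_j=N/\theta_j+n^8\lambda_jI,\qquad\Psi_j=\ln\det(I+Q_j^{-1}P).$$
Let $E_j$ be spanned by the eigenvectors of $Q_j^{-1}P$ with eigenvalue above $1/(2d)$, and let $m_j=\dim E_j$. Neither $m_j$ nor $\Psi_j$ increases as $N$ grows. Also $m_j\le m_{j+1}$ and $0\le\Psi_j\le\ell m_j+1/2$.

Consider a new $\lambda_j$-key. On $E_j$ we have $|u|_{Q_j}^2\le2d|u|_P^2$. So Lemma 9 applies to $E_j$, and $|u|^2_{Q_{j+1}}\le\lambda_j^{29}|u|^2$ there. Put $N'=\lambda_j^2N_{\rm key}$. With probability at least $0.9$, the matrix $N'$ has $m'\ge m_j/8$ eigenvalues above $100$ relative to $Q_{j+1}$.

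The points of the key have norm $\lesssim\lambda_j^{-1/2}$, and $N$ includes the vectors $F(e_l)$. Regularity therefore gives $N'\preceq P+Q_{j+1}$. Add to $Q_{j+1}$ the part of $N'$ belonging to these $m'$ eigenvalues. This increases $\ln\det Q_{j+1}$ by at least $m'\ln101$, and $\ln\det(P+Q_{j+1})$ by at most $m'\ln2$. So $\Psi_{j+1}$ decreases by at least $m_j/8$.

W.h.p. half of the $k$ keys succeed. Then the final value of $m_j$ is at most $32\ell/k$ times the value of $m_{j+1}$ before these keys. As $m_{h+1}\le d$, we end with $m_1=0$. Thus $P\preceq Q_1\preceq N/\theta+\lambda_1^{1/5}I$. ∎

**Algorithm 2 (Norm).** Fix an integer $h$ and large constants $C_2\ll C_3$.

1. If $\ell\le C_3\,30^h\log_2d$, use Lemma 8 and stop.
2. Put $\theta=2^{-\ell/C_2}$. Compute and store the keys of Lemma 10, then erase the auxiliary matrices.
3. Pass to coordinates in which the matrix $M'$ of (5) is the identity. Call Norm there and transform its answer back.

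**Theorem 1.** *For every $\gamma>0$ there are a constant $C(\gamma)$ and a randomized method with the following property. For every monotone $g$ with $|g|\le1$, and every oracle with error at most $2^{-L^3}$, it returns $\hat x$ with $\mathrm{Gap}(\hat x)\le\varepsilon=d^{-K}$ with probability at least $0.99$. It uses $d^{1+\gamma}L^{O(1)}$ bits and at most*
$$d^{\,C(\gamma)\log K}$$
*queries.*

*Proof.* *Reduction to Solve.* Put $\epsilon=\varepsilon/(Cd^2)$. Let $\pi$ be the gauge of $Q$, let $t=(\pi-1+\epsilon)_+$ and $\omega=(1-t/\epsilon)_+$, and let $\nabla t$ denote a subgradient. Define on $\mathbb R^d$
$$G(x)=\omega(x)g(x)+\epsilon^{-3}t(x)\nabla t(x)+\epsilon x .$$
For differences between two points, the first term contributes at least $-|\Delta t|\,|\Delta x|/\epsilon$ to $\langle\Delta G,\Delta x\rangle$. The second contributes at least $(\Delta t)^2/\epsilon^3$. So $G$ is $(\epsilon/2)$-strongly monotone.

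Let $x_*$ be the zero of its maximal monotone extension. It lies in $Q$, because $\langle G(x),x\rangle>0$ outside $Q$. Solve$(O(L))$ and a projection give $\hat x\in Q$ with $|\hat x-x_*|\le\epsilon$.

For $u\in Q$, put $\bar u=(1-\epsilon)(u+\hat x)/2$, so that $G(\bar u)=g(\bar u)+\epsilon\bar u$. Both $\bar u-u$ and $x_*-\bar u$ equal $(\hat x-u)/2$ up to $O(\epsilon d)$. Monotonicity gives
$$\tfrac12\langle g(u),\hat x-u\rangle\le\langle g(\bar u),x_*-\bar u\rangle+O(\epsilon d)\le O(\epsilon d^2).$$
Hence $\mathrm{Gap}(\hat x)\le\varepsilon$.

*Queries.* Take $h=\lceil1/\gamma\rceil$. Let $\mathcal C(\ell)$ bound the cost of running Norm$(\ell)$ and reading one entry. In Step 2 every $\lambda_j$ is at least $\theta$. If $C_2$ is large, all calls to Norm in this step, including those inside Solve, have parameter at most $\ell/2$. By (5), the call in Step 3 has parameter at most $(1-c\,30^{-h})\ell$. There are $d^{O(1)}$ calls, and each concerns an operator that costs $d^{O(1)}$ evaluations of $H$. Hence
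$$\mathcal C(\ell)\le d^{O(1)}\,\mathcal C\bigl((1-c\,30^{-h})\ell\bigr).$$
The recursion has depth $O(30^h\log K)$ and base cost $d^{O(30^h)}$. Together with Lemma 6, this gives the query bound.

*Memory and failure.* Each level stores $d^{1/h}L^{O(1)}$ vectors and the workspace of Lemma 1. There are $\exp(O_\gamma(\log^2d))$ randomized steps, so a union bound completes the proof. ∎

## 6 Lower Bound for Variational Inequalities with Strongly Monotone Operator

**Theorem 2.** *There are absolute constants $c,K_0>0$ such that the following holds for fixed $\gamma\in(0,1)$ and $K\ge K_0$. Suppose a randomized method with $d^{2-\gamma}$ bits attains $\mathrm{Gap}\le d^{-K}$ with probability at least $1/2$, for every Lipschitz and strongly monotone $g$ on $\mathbb B$ with $|g|\le1$ and every oracle with error $2^{-d}$. Then it makes at least $d^{\,c\gamma\log K}$ queries.*

Let $D=\lfloor c_1\log K\rfloor$ with $c_1$ small. Put
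$$R=d^D,\qquad m=2\lfloor d/(8D)\rfloor,\qquad k'=4\lceil d^{1-\gamma/2}\rceil .$$
The next two lemmas are proved in Appendix B.

**Lemma 11.** *For $d'\le2d$, there are a centered Gaussian field $\psi:\mathbb R^{d'}\to\mathbb R^d$ with $\psi(0)=0$ and a number $\eta=R^{-O(1)}$ with the following properties.*

*(i) With probability $1-o(1)$, $\psi$ is $(d^{-3}/2)$-Lipschitz on the ball of radius $2^d$.*

*(ii) Let $z_0=0,z_1,\dots,z_t$, with $t\le2R$, be $2^{-2d}$-separated points of this ball. Let the maps $z_i\mapsto\zeta_i$ and $z_i\mapsto\Delta_i$ be $\eta$-Lipschitz and vanish at $z_0$. Then the vectors $(\psi(z_i))_{i\ge1}$ and $(\psi(z_i+\zeta_i)+\Delta_i)_{i\ge1}$ have densities. Their logarithms differ by at most $1/(10R)$ wherever the squared Mahalanobis norm for the first vector is at most $R^4$.*

**Lemma 12.** *Let $A\in\mathbb R^{m\times d}$ have independent $N(0,1/d)$ entries. Let $O$ be an independent Haar matrix in $SO(m)$, and put $W=(1+d^{-3})I+O$.*

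*(i) A procedure adaptively chooses at most $k'$ orthonormal vectors $v$, spanning a space $V$, and sees $Av$, $OAv$ and $A^TWAv$. Except with probability $2e^{-k'^2}$, the restriction $A|_V$ has at most $k:=Ck'(k'/m)^{1/3}$ singular values below $d^{-2}$.*

*(ii) A procedure adaptively applies $O$ to at most $k'$ vectors. With probability $1-o(1)$, no $u$ in their span has $|Wu-e_1|\le d^{-2}$.*

*Proof of Theorem 2.* **The operator.** Take independent copies $(A_j,W_j)$ for $j\le D$. Put $w_j=R^{C_4 5^{D-j}}$ with $C_4$ large, and define
$$\Lambda_jx=(x,w_1A_1x,\dots,w_jA_jx),\qquad\Lambda=\Lambda_D,$$
$$g_0(x)=x+\sum_{j=1}^Dw_j^2A_j^TW_jA_jx+\psi(\Lambda x)-d^{-10}w_DA_D^Te_1 .$$
Let $g=g_0/(40w_1^2)$. The choice of $D$ and $K_0$ gives $\varepsilon\le w_1^{-10}$.

With probability $1-o(1)$, Lemma 11(i) holds and the stacked matrix $(A_j)$ has singular values in $[1/3,2]$. Then $g$ is $1$-Lipschitz, $|g|\le1$, and
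$$\langle g_0(x)-g_0(x'),x-x'\rangle\ge d^{-3}|\Lambda(x-x')|^2/2 .$$
The solution satisfies $|\Lambda x_*|\le2d^{-7}$. So it is interior, $g_0(x_*)=0$, and
$$|w_D^2W_DA_Dx_*-d^{-10}w_De_1|\le3.\tag{7}$$
Testing the gap at the midpoint of $\hat x$ and $x_*$ shows that a successful output has $|\hat x-x_*|\le2w_1^{-7/2}$.

The oracle rounds each query toward zero to the grid $2^{-2d}\mathbb Z^d$ and returns the exact value there. We may assume that the method is deterministic, that it queries grid points, and that its rounded output is its last query.

**Simulation at level $j$.** Condition on all pairs except $(A_j,W_j)$, and consider any strategy that makes at most $2R$ queries. A *difference* is a difference of two points among $0$ and the queries. Maintain a subspace $V$, initially $\{0\}$. Before each answer, add differences to $V$ one at a time, as long as some difference $e$ has
$$\mathrm{dist}(e,V)>\theta_j|\Lambda_{j-1}e|,\qquad\theta_j=\eta/(20w_j^2).$$
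Stop if $\dim V$ reaches $k'$.

Let $\Pi$ be the current projector onto $V$. Replace $A_jx$ by $A_j\Pi x$ everywhere in $g_0$, including in $\Lambda$. If $\|A_j\|\le2$, this change has the form in Lemma 11(ii). A simulator draws each answer from its conditional law, given the earlier answers, under the modified operator. For $j<D$ it needs only the data in Lemma 12(i). For $j=D$ we give it $A_D$, and it needs only the data in Lemma 12(ii).

Each conditional density is a ratio of two joint densities. The squared Mahalanobis norm of the true noise is dominated by a chi-square variable with $2Rd$ degrees of freedom. Consequently, for every event depending on the matrices and the stopped transcript,
$$\mathbb P(\text{event},\ \|A_j\|\le2)\le2\,\mathbb P_{\rm sim}(\text{event})+e^{-d^3}.\tag{8}$$

**Induction over levels.** A *run* is a sequence of consecutive queries of the method, started at any time in any memory state. Put $p=\lfloor\sqrt{k'/(8k)}\rfloor\ge d^{\gamma/13}$, and suppose that the method makes at most $p^D\le R$ queries.

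We claim that, with probability $1-o(1)$, the following holds for all $j<D$. For any two runs of length $p^j$, there is a subspace $U$ with $\dim U\le k$ such that every difference $e$ of their combined queries satisfies
$$\mathrm{dist}(e,U)\le\beta_j|\Lambda_je|,\qquad\beta_0=0,\quad\beta_j=d^3/w_j.\tag{9}$$
This is clear for $j=0$. Assume it for $j-1$, and split two runs of length $p^j$ into $2p$ runs of length $p^{j-1}$. Then all their differences satisfy (9) at level $j-1$ with one subspace of dimension at most $4p^2k\le k'/2$.

It follows that the construction of $V$ does not stop. Otherwise the $k'$ added vectors $e/|\Lambda_{j-1}e|$ would span a volume of at least $\theta_j^{k'}$. They have norm at most one and lie within $\beta_{j-1}$ of a subspace of half that dimension. So the volume is at most $(k'\beta_{j-1})^{k'/2}$. This is a contradiction, since $w_{j-1}=w_j^5$ for $j\ge2$.

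There are at most $R^24^{d^{2-\gamma}}$ pairs of runs. By (8), Lemma 12(i) and a union bound, for every pair $A_j|_V$ has at most $k$ singular values below $d^{-2}$. Let $U$ be spanned by the corresponding right singular vectors. Then
$$\mathrm{dist}(e,U)\le\mathrm{dist}(e,V)+d^2|A_j\Pi e|\le\beta_j|\Lambda_je|,$$
which proves the claim.

**The last level.** By the same volume argument, the construction at level $D$ does not stop during the whole execution. A successful output has $|\Lambda\hat x|\le1$, so $|\hat x-\Pi\hat x|\le\theta_D$. By (7), the vector $u=d^{10}w_DA_D\Pi\hat x\in A_DV$ satisfies $|W_Du-e_1|\le d^{-2}$. By (8) and Lemma 12(ii), this has probability $o(1)$. So a successful method makes at least $p^D\ge d^{c\gamma\log K}$ queries. ∎

**Corollary 1.** *Fix $\gamma\in(0,1)$, and let $K_0\le K=d^{o(1)}$. With $d^{1+\gamma}$ bits of memory and oracle error $2^{-d}$, the randomized complexity of monotone VIs on the unit ball at accuracy $d^{-K}$ is $d^{\Theta(\log K)}$.*

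**Remark 2.** The proof of Theorem 2 also covers exact answers, provided that queries have at most $2d$ binary digits per coordinate. It does not cover exact answers at arbitrary real points.

## 7 Applications to Saddle Point Problems

**Corollary 2.** *Let $f$ be continuous and convex-concave on $Q=Q_1\times Q_2$. Suppose its operator of partial subgradients $g=(\nabla_uf,-\nabla_vf)$ satisfies $|g|\le1$. The bounds of Theorem 1 hold for finding a pair with duality gap at most $\varepsilon$. In particular, they hold for convex minimization.*

*Proof.* Let $\hat x=(\hat u,\hat v)$ have $\mathrm{Gap}(\hat x)\le\epsilon$, and put $\varphi(t)=f(\hat u+t(u-\hat u),\hat v)$. Then $-\varphi'(t)\le\min\{\epsilon/t,2d\}$ almost everywhere. Hence
$$f(\hat u,\hat v)-f(u,\hat v)\le\epsilon\bigl(2d+\ln(1/\epsilon)\bigr).$$
The same argument applies to $v$. Take $\epsilon=\varepsilon/(Cd)$. ∎

## 8 Conclusions

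A power of $1/\varepsilon$ is not needed to solve monotone VIs with little memory, although it is needed for feasibility problems [11]. A polynomial number of queries is not enough either. For every memory exponent strictly between one and two, in the range of Corollary 1, the complexity is
$$\exp\Bigl(\Theta\Bigl(\log d\cdot\log\frac{\log(1/\varepsilon)}{\log d}\Bigr)\Bigr).$$

The result concerns oracle complexity, and the constants in the exponent are large. Our $C(\gamma)$ is exponential in $1/\gamma$, so we do not obtain the same bound with $d\,\mathrm{polylog}(1/\varepsilon)$ bits. The hard operators are not gradients, so Theorem 2 does not decide whether convex minimization admits polynomially many queries with nearly linear memory [5, Question 2].

## Appendix A

*Proof of Lemma 9.* Here the constants hidden in $\lesssim$ do not depend on $C_1$. We restrict throughout to $|Z_i|\le2d$, since w.h.p. even $|Z_i|\le d$.

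**Step 1: bounds.** Put $z_i=X+Z_i$ and $g_i=f_i+\lambda z_i-Sz_i$. Then $|g_i|_{M^{-1}}\lesssim|z_i|_M$ and $\langle g_i,z_i\rangle\gtrsim|z_i|_M^2$. Write $y=(S+M)w$, and denote means over $i$ by bars. Equation (6) gives
$$\langle\bar g,\bar z-w\rangle=\langle Mw+\lambda\bar Z,\bar z-w\rangle .$$
Hence $|X|_M^2\lesssim1+|X|_M$, and $|X|_M\lesssim1$.

The set $\mathcal Y$ contains the unit ball of $|\cdot|_{M^{-1}}$. So $f_i$ and $MX$ lie in $d^{O(1)}\mathcal Y$. All values of $F$ used below have norm at most $1/\lambda$.

**Step 2: smoothing, for the analysis only.** For $t\le\lambda^2$, let $F_t$ be the Yosida approximation: $F_t(z+tf)=f$ for $f\in F(z)$. The matrices $t\,DF_t$ are firm, and Step 1 also holds for $F_t$.

A solution $(X,f)$ of (6) also solves (6) for $F_t$, with shifts $Z_i'=Z_i+tf_i$. For fixed $y$, any two solutions satisfy $\sum\langle\Delta f_i,\Delta Z_i\rangle\ge0$. So the map $Z'\mapsto Z$ is $1$-Lipschitz. It changes the Gaussian density by a factor of at most $2$ on our bounded region. Thus, up to a factor of $2$, we may bound probabilities of events in $(X,f,Z')$ by using $F_t$ with Gaussian shifts.

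We do so, and write $J_i=DF_t(x+Z_i)$ and $J=\lambda I+\frac1n\sum J_i$.

**Step 3: volume inequalities.** Given the shifts, $X$ has density $\det J/\mathrm{vol}\,\mathcal Y$ on the preimage $\mathcal X$ of $\mathcal Y$. By Step 1 there is $\beta\gtrsim1$ with the following property. Replace at most $d$ of the weights $1/n$ in (6) by numbers in $[0,\beta]$, and add a term $aMx$ with $a\in[0,\beta]$. The resulting map $\Phi$ is injective and sends $\mathcal X$ into $(1+1/d)\mathcal Y$. Therefore
$$\int_{\mathcal X}\det D\Phi\le3\,\mathrm{vol}\,\mathcal Y.\tag{10}$$

Fix $i$. Let $\Sigma$ be a set that depends on $x$ and on the shifts other than $Z_i$, and always has Gaussian measure at most $\pi$. We claim that
$$\mathbb P\bigl(Z_i\in\Sigma(X)\bigr)\lesssim\pi/(t\lambda)+n^{-2}.\tag{11}$$

Let $p(s)$ be $\det J$ with the $i$-th weight replaced by $s$. It is a polynomial of degree at most $d$, nonnegative for $s\ge0$, and $|p'(0)|\le p(0)\,d/(t\lambda)$. The Markov and Nikolskii inequalities bound $\max_{[0,\beta]}|p''|$ by $d^{O(1)}$ times the average of $p$ on $[0,\beta]$. So
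$$p(1/n)\lesssim p(0)/(t\lambda)+n^{-2}\operatorname{avg}_{[0,\beta]}p .$$
Integrate the second term by (10). For the first term, enlarge $\mathcal X$ to the preimage of $(1+1/d)\mathcal Y$ under the map without sample $i$. This set and $p(0)$ do not depend on $Z_i$. Integrating over $Z_i$ first gives (11).

**Step 4: the values $f_i$ have large rank on $E$.** Take $t=\lambda^2$, $\tau=\lambda^{10}$ and $m=\dim E\ge1$. Let $\phi_i$ be the projection of $F_t(x+Z_i)$ onto $E$. On $E$, put
$$G=\tau^2I+\sum_i\phi_i\phi_i^T,\qquad G_i=G-\phi_i\phi_i^T .$$

For a unit vector $u$, the function $\langle F_t,u\rangle$ has derivative at least $t|J_i^Tu|^2$ along $u$. Integrating along lines gives, for fixed $x$,
$$\mathbb P\bigl(|\langle F_t(x+Z_i),u\rangle|\le s,\ |J_i^Tu|\ge\xi\bigr)\le s/(t\xi^2).$$
Apply this to each eigenpair $(s^2,u)$ of $G_i$, with $\xi=s\lambda^2/\tau$. The union of these events has measure $\pi\le d\lambda^4$. By (11), with probability $1-o(1)$, the following holds at $X$ for every $i$:
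$$\phi_i^TG^{-1}\phi_i\le\tfrac12\quad\Longrightarrow\quad|J_i^Tu|\le\sqrt d\,\lambda^2|u|_G/\tau\quad\text{for all }u\in E.\tag{12}$$
Here we used that the premise is equivalent to $\phi_i^TG_i^{-1}\phi_i\le1$.

Suppose that (12) holds and that fewer than $m/8$ singular values of $[\phi_1,\dots,\phi_n]$ are at least $\tau/4$. Then $\sum\phi_i^TG^{-1}\phi_i<m/4$. So the set $\mathcal I$ of indices violating the premise of (12) has size less than $m/2$. Also $G\preceq2\tau^2I$ on a subspace $U\subseteq E$ of dimension $j\ge7m/8$. Put
$$A=\lambda I+\frac1n\sum_{i\notin\mathcal I}J_i,\qquad B=M+\sum_{i\in\mathcal I}J_i .$$
By (12) and the hypothesis on $E$, we have $|A^Tu|_{M^{-1}}\le2n^{-3}|u|_M$ on $U$.

In coordinates where $M=I$, the matrix $A$ is therefore within $2n^{-3}$ of a matrix $A_0$ of corank at least $j$. In the same coordinates, $\|(A+sB)^{-1}\|\le n$ for $s\ge1/n$. For such $s$, $\det(A+sB)$ agrees within a factor of $2$ with
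$$\det(A_0+sB)=s^jp_1(s),$$
where $p_1$ is a polynomial of degree at most $d$.

By the Chebyshev and Nikolskii inequalities, $|p_1(1/n)|$ is at most $Cd^2$ times the average of $|p_1|$ on $[\beta/d^2,\beta]$. Also $\det J\le\det(J+M/n)=\det(A+B/n)$, because $J$ is monotone. Hence
$$\det J\le Cd^2\Bigl(\frac{d^2}{n\beta}\Bigr)^{7m/8}\operatorname{avg}_{s\in[\beta/d^2,\beta]}\det(A+sB).$$
Integrate by (10), and sum over the at most $(2n)^{m/2}$ possible sets $\mathcal I$. For large $C_1$ the total probability is $o(1)$.

Thus, with probability $1-o(1)$, there is a subspace of $E$ of dimension at least $m/8$ on which
$$\sum_i\langle f_i,u\rangle^2\ge\tau^2|u|^2/16.\tag{13}$$

**Step 5: the key recovers the values $f_i$.** Put $\eta=\lambda^{100}$ and $\vartheta=\lambda^{11}$. Call a point $z$ of the region in Step 1 *singular* if $F(z+3\eta\mathbb B)$ does not lie within $\vartheta$ of any line.

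At a singular point this set contains the vertices of a triangle of area at least $\vartheta^2/2$. The projection of the triangle to some coordinate plane contains a disc of radius $\varrho\gtrsim\lambda\vartheta^2$.

Take two singular points that lie in one translate of this plane and whose discs have centers within $\varrho$. For $a,a'$ in their triangles, monotonicity gives $\langle a-a',z-z'\rangle\ge-12\eta/\lambda$. Choose the projection of $a-a'$ to have length $\varrho$ and to point along $z'-z$. Then $|z-z'|\le12\eta/(\lambda\varrho)$.

So, in each translate, these points are covered by $O((\lambda\varrho)^{-2})$ discs of that radius. The singular set therefore has Gaussian measure $\lesssim\eta^2\lambda^{-96}$ around any center. Apply Step 2 and (11) with $t=\eta\lambda$, noting that $|Z_i'-Z_i|\le\eta$. With probability $1-o(1)$, every set $F(z_i+2\eta\mathbb B)$ lies within $\vartheta$ of a line.

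Fix $i$, and choose $l$ such that the unit direction of this line has $l$-th coordinate at least $d^{-1/2}$ in absolute value. Let $a^\pm$ be the vectors of the key at $\hat X+Z_i\pm\eta e_l$. Monotonicity and $|\hat X-X|\le\lambda^{120}$ give
$$a_l^--\vartheta\le(f_i)_l\le a_l^++\vartheta .$$
Hence $f_i$ lies within $O(\sqrt d\,\vartheta)$ of the segment $[a^-,a^+]$. It follows that
$$\sum_i\langle f_i,u\rangle^2\le2|u|_{N_{\rm key}}^2+Cnd\,\vartheta^2|u|^2 .$$
Together with (13), this proves the lemma. ∎

## Appendix B

*Proof of Lemma 11.* Let $\tau=1/(20d'R)$. Take a smooth $\varphi:\mathbb R^{d'}\to[0,1]$ that is supported in $[0,1]^{d'}$, equals $1$ on $[\tau,1-\tau]^{d'}$, and has derivatives up to order three bounded by $R^{O(1)}$. Put $\mathsf k(z)=\int\varphi(z+u)\varphi(u)\,du$.

Let $\psi_0$ have independent stationary Gaussian coordinates, each with covariance
$$a^2\sum_ss^2\,\mathsf k\bigl((z-z')/s\bigr),$$
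where $s$ ranges over the powers of two in $[2^{-3d},2^{3d}]$. Set $\psi=\psi_0-\psi_0(0)$. By Dudley's entropy bound, the expected supremum of $\|D\psi\|$ on the ball is at most $aR^{O(1)}$. So (i) holds for some $a=R^{-O(1)}$.

For (ii), let $\Gamma,\Gamma'$ be the covariance forms of one coordinate at the two sets of points. We regard them as forms on coefficient vectors $c=(c_0,\dots,c_t)$ with zero sum. Define
$$\|c\|_*=\min\Bigl\{\sum|f_{ij}|\,|z_i-z_j|:\ c=\sum f_{ij}(e_i-e_j)\Bigr\}.$$

First, $\Gamma(c)\ge R^{-O(1)}\|c\|_*^2$. To see this, decompose $c$ along a minimum spanning tree. Some edge, of length $r$ and with coefficient $f$, has $|f|r\ge\|c\|_*/t$. Its two sides are at distance at least $r$, and their coefficients sum to $\pm f$.

Choose a scale $s\in[r/(4\sqrt{d'}),r/(2\sqrt{d'})]$. Its contribution to $\Gamma(c)$ is an average over randomly shifted grids of mesh $s$. With probability at least $1/2$, every point lies in the inner part of its cell, and no cell meets both sides. So the contribution is at least $a^2s^2f^2/(2t+2)$, as required.

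Second, $|\Gamma(c)-\Gamma'(c)|\le\eta R^{O(1)}\|c\|_*^2$. Let $\omega$ be a smooth cutoff that equals $1$ for $|v|\le2\sqrt{d'}$ and $0$ for $|v|\ge4\sqrt{d'}$. The function
$$\mathsf h(z,v)=\bigl(\mathsf k(z+\eta v)-\mathsf k(z)\bigr)\,\omega(v)$$
has Hessian bounded by $\eta R^{O(1)}$. When $|v|\le|z|$, the cutoff has no effect.

Put $y_i=(z_i,\zeta_i/\eta)$. Scale $s$ contributes $a^2\sum c_ic_js^2\mathsf h((y_i-y_j)/s)$ to $\Gamma'(c)-\Gamma(c)$. Insert the optimal decomposition of $c$ twice, and bound each mixed second difference by the Hessian. Summing over the scales gives the estimate.

Finally, $|\sum c_i\Delta_i|\le\eta\|c\|_*$. So the covariances agree within a factor $1\pm\eta R^{O(1)}$, and the means differ by $\eta R^{O(1)}$ in Mahalanobis norm. A sufficiently small $\eta=R^{-O(1)}$ gives (ii). ∎

*Proof of Lemma 12.* (i) We may assume that there are exactly $k'$ queries $v_j$. Put $u_j=Av_j$, and let $\mathcal U$ be the span of these vectors. The matrix $A^T$ is applied only to the vectors $Wu_j$. By Gaussian conditioning,
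$$u_j-b_j\in\mathrm{span}\{Wu_i:i<j\},$$
where the $b_j\sim N(0,I/d)$ are independent and can be drawn in advance, independently of $O$. Let $B=[b_1,\dots,b_{k'}]$, and let $\mathcal B$ be its range.

The matrices with least singular value at least $\frac12\sqrt{m/d}$ have probability at least $1/2$. Apply Gaussian concentration to the Frobenius distance from this set. Except with probability $e^{-k'^2}$, the matrix $B$ has at most $Ck'^2/m$ singular values below $\frac14\sqrt{m/d}$.

Suppose that $A|_V$ has $k_0$ singular values below $d^{-2}$, and put $s=(k'/m)^{1/3}$. Define $u(c)\in\mathcal U$ by $Wu(c)=\sum c_j(u_j-b_j)$. On a subspace of dimension at least $k_0-Ck'^2/m$, we have
$$|u(c)|\ge|c|/(24\sqrt d),\qquad\mathrm{dist}(Wu(c),\mathcal B)\le d^{-2}|c| .$$
So $\mathcal U$ has a subspace of that dimension on which
$$\mathrm{dist}\bigl((I+O)u,\mathcal B\bigr)\le s|u|.\tag{14}$$

Let $\tilde u_j$ be the Gram–Schmidt basis of $\mathcal U$, and put $f_j=O\tilde u_j$. Let $\tilde f_j$ be the component of $f_j$ orthogonal to $\mathcal B$, to $\tilde u_1,\dots,\tilde u_j$, and to $f_1,\dots,f_{j-1}$.

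Given the past, $f_j$ is uniform on the unit sphere of a space of dimension at least $m/2$. The vector $f_j-\tilde f_j$ is its projection onto at most $2k'$ dimensions. Comparing beta moments with chi-square moments gives the conditional bound $\mathbb E\exp(m|f_j-\tilde f_j|^2/8)\le2^{k'}$. Hence, except with probability $e^{-k'^2}$,
$$\sum_j|f_j-\tilde f_j|^2\le16k'^2/m .$$

Write $\tilde U,F,\tilde F$ for the matrices with these columns. Then $N=\tilde F^T\tilde U$ is a strictly triangular contraction, and
$$\tilde F^T(I+O)\tilde U=I+N-(F-\tilde F)^TF .$$
By (14), the number $k_1$ of singular values of $I+N$ that are at most $2s$ satisfies $k_1\ge k_0-Ck'^2/(ms^2)$.

The matrix $T=(1+s)I+N$ is triangular, and its symmetric part is at least $sI$. Therefore
$$k_1/(9s)\le s\|T^{-1}\|_F^2\le\mathrm{tr}\,T^{-1}\le k' .$$
This gives $k_0\le Csk'$.

(ii) The eigenangles of $O$ have one-point density $O(m)$ [17, Chapter 3]. So $\|W^{-1}\|\le m^{3/2}$ with probability $1-o(1)$. On this event, $|Wu-e_1|\le d^{-2}$ implies $|(I+O)u-e_1|<1/m$.

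Whether such a $u$ exists in the queried span is determined by the transcript. Since $k'<m$, the transcript has the same law when $O$ is uniform among orthogonal matrices of determinant $-1$. Such a matrix has a unit eigenvector $y$ with $O^Ty=-y$, and $y$ may be taken uniform on the sphere. For every $u$ we then have $|(I+O)u-e_1|\ge|y_1|$. This is at least $1/m$ with probability $1-o(1)$. ∎
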